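\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\sU}{\mathsf U}
\newcommand{\sV}{\mathsf V}
\newcommand{\sT}{\mathsf T}
\newcommand{\bG}{\mathbf G}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{conj}{Conjecture}[section]

\begin{document}
\title[Non-abelian cocycles over parabolic actions]{Global rigidity of non-abelian cocycles over higher rank parabolic actions}
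\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify all smooth cocycles with values in a compact Lie group, or in a connected amenable Lie group, over the $\Z^2$ and $\R^2$ parabolic actions on $(SL(2,\R)\times SL(2,\R))/\Gamma$, for $\Gamma$ irreducible and co-compact. Up to smooth cohomology, each cocycle is given by a homomorphism of the acting group and a commuting homomorphism of the fundamental group. No smallness is assumed. The same holds for a class of abelian unipotent actions on other compact quotients, including quotients of $SL(n,\R)$, $n\ge 4$.
\end{abstract}

\maketitle

\section{Introduction}

A smooth function must satisfy infinitely many independent conditions in order to be a coboundary for a horocycle flow \cite{FF} or a horocycle map \cite{T}. In higher rank these conditions follow from the cocycle equation. Mieczkowski \cite{M} proved that smooth real cocycles over the unipotent $\R^2$ action on an irreducible quotient of $SL(2,\R)\times SL(2,\R)$ are cohomologous to constants, and Damjanovi\'c and Tanis \cite{DT} proved this for its $\Z^2$ subactions. Other groups were treated by Ram\'irez \cite{R} and Wang \cite{W1}, and tame estimates for discrete actions were obtained by Tanis and Wang \cite{TW1,TW2}. These theorems are linear, and they rest on the decomposition of $L^2$ into irreducible representations. Nonlinear rigidity of parabolic actions has been approached by combining such linear results with a KAM iteration \cite{DK,W2,DFS}, which applies only to small perturbations.

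The first nonlinear problem in this subject is to classify cocycles with values in a non-abelian Lie group. Over hyperbolic actions it is studied by means of stable and unstable holonomies \cite{KNT,KN}, which parabolic actions do not have. Rigidity of real cocycles does not settle it either. Over a Diophantine translation all smooth real cocycles are cohomologous to constants, while Eliasson \cite{E} found $SO(3)$-valued cocycles, arbitrarily close to constants, which are not. Over circle rotations there is a global theory based on renormalization, see \cite{Kr,F,Ka}.

In this paper we solve the problem for compact groups and for connected amenable groups, over the actions of \cite{M,DT} and many others. Every smooth cocycle, however large, is smoothly cohomologous to an algebraic one. To our knowledge this is the first global rigidity theorem for non-abelian cocycles over unipotent actions.

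The proof uses neither a KAM iteration nor models of irreducible representations. Let $u_j^t$ and $v_j^t$ be the upper and lower unipotent subgroups of the $j$-th copy of $SL(2,\R)$. The elements $u_j^{2N}$ and $v_j^{2/N}$ generate a free group, whose spectral gap on $G/\Gamma$ does not depend on $N$. Given a unitary cocycle, we let $u_j^{2N}$ act on vector valued functions through the cocycle, and $v_j^{2/N}$ by translation. We show that the groups of operators obtained for $j=1$ and $j=2$ commute in the limit $N\to\infty$. Thus a cocycle over an abelian group produces two commuting non-amenable groups. This forces decay of twisted ergodic averages outside a space of bounded dimension, and that space can be followed from one scale to the next. We then solve the linear equation twisted by the cocycle, and use it to construct an invariant flat connection. The idea of playing a spectral gap against a commuting group comes from Popa's work on measurable superrigidity \cite{P}.

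\subsection{The actions and the twisted operators}

Let $G$ be a connected semisimple linear Lie group without compact factors, with Lie algebra $\g$. Let $\Gamma$ be an irreducible co-compact lattice, and give $M=G/\Gamma$ its invariant probability measure. Let $A$ be a closed subgroup of a connected abelian unipotent subgroup of $G$, acting on $M$ by left translations. Put
$$
u^t=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad v^t=\begin{pmatrix}1&0\\t&1\end{pmatrix}.
$$
Given a homomorphism $SL(2,\R)\times SL(2,\R)\to G$ with finite kernel, we write $u_j^t$, $v_j^t=\exp(tV_j)$ and $\g_j$ for the images of $u^t$, $v^t$ and $sl(2,\R)$ from the $j$-th factor. We call the homomorphism a \emph{pair} if $u_1=u_1^1$ and $u_2=u_2^1$ belong to $A$.

The action of $A$ is \emph{admissible} if it is uniquely ergodic and the subalgebras $\g_1,\g_2$ of all pairs together generate $\g$. The following actions are admissible for every $\Gamma$ as above.
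\begin{enumerate}
\item $G=SL(2,\R)^d$ with $d\ge2$, and $A$ is the upper unipotent group $\R^d$ or a lattice $S_1\Z\times\dots\times S_d\Z$ in it. For $d=2$ these are the actions of \cite{M,DK,DT}.
\item $G=SL(p+q,\R)$ with $p,q\ge2$, and $A$ consists of the matrices $\left(\begin{smallmatrix}I_p&X\\0&I_q\end{smallmatrix}\right)$ with $X$ real, or with $X$ integral.
\item $G=Sp(2n,\R)$ with $n\ge2$, and $A$ is as in (2) with $p=q=n$ and $X$ symmetric.
\end{enumerate}
In (2), any two matrix entries of $X$ in different rows and columns give a pair. In (3), take two diagonal entries and conjugate by $GL(n,\Z)$. The connected groups in this list are horospherical, hence uniquely ergodic \cite{B,EP}. For a lattice in one of them, the average of the translates of any invariant probability measure is therefore Haar measure. Since Haar measure is ergodic for the lattice by the Howe--Moore theorem, the lattice is uniquely ergodic too.

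A \emph{smooth cocycle} with values in a Lie group $L$ is a $C^\infty$ map $\beta:A\times M\to L$ with $\beta(aa',x)=\beta(a,a'x)\beta(a',x)$. Two cocycles are \emph{smoothly cohomologous} if
\begin{equation}\label{cohom}
\beta'(a,x)=P(ax)\beta(a,x)P(x)^{-1}
\end{equation}
for some smooth $P:M\to L$. A matrix valued cocycle defines a representation of $A$ on vector valued functions:
\begin{equation}\label{twist}
(\tilde a\psi)(x)=\beta(a,a^{-1}x)\,\psi(a^{-1}x).
\end{equation}

\subsection{Results}

The action is assumed to be admissible throughout. Sections \ref{s:high} and \ref{s:linear} treat the linear equation twisted by an arbitrary unitary cocycle.

\begin{theorem}\label{linear}
Let $\beta:A\times M\to U(r)$ be a smooth cocycle.
\begin{enumerate}
\item[(a)] If $\psi\in L^2(M,\C^r)$ and $\tilde a\psi-\psi$ is smooth for every $a\in A$, then $\psi$ is smooth.
\item[(b)] If $b:A\to C^\infty(M,\C^r)$ satisfies $b(aa')=b(a)+\tilde a\,b(a')$, then
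$$b(a)=\tilde a\psi-\psi+c(a),$$
where $\psi$ is smooth and $c$ is a homomorphism from $A$ to the finite dimensional space of invariant vectors of \eqref{twist}.
\end{enumerate}
\end{theorem}

Our main result is deduced from this in Section \ref{s:main}. Let $\tilde G$ be the universal cover of $G$ and let $\tilde\Gamma=\pi_1(M)$ be the preimage of $\Gamma$. Connected unipotent groups are simply connected, so we may regard $A$ as a subgroup of $\tilde G$.

\begin{theorem}\label{main}
Let $L$ be a compact Lie group or a connected amenable Lie group, and let $\beta:A\times M\to L$ be any smooth cocycle. Then there are homomorphisms $z:A\to L$ and $\rho:\tilde\Gamma\to L$ with commuting images, and a smooth map $\Phi:\tilde G\to L$, such that
\begin{equation}\label{normal}
\beta(a,g\tilde\Gamma)=\Phi(ag)\,z(a)\,\Phi(g)^{-1},\qquad \Phi(g\gamma)=\Phi(g)\rho(\gamma)
\end{equation}
for all $a\in A$, $g\in\tilde G$, $\gamma\in\tilde\Gamma$. The conjugacy class of $(z,\rho)$ is determined by $\beta$, and it is a complete invariant of smooth cohomology.
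\end{theorem}

Thus the skew product $(x,l)\mapsto(ax,\beta(a,x)l)$ is always smoothly conjugate to the algebraic action $[g,l]\mapsto[ag,z(a)l]$ on $(\tilde G\times L)/\tilde\Gamma$. Amenable targets are natural here, since a cocycle over an abelian group with values in a real algebraic group can always be reduced measurably to an amenable subgroup \cite[Chapter 9]{Z}.

\begin{corollary}\label{cor}
Let $L$ be as in Theorem \ref{main}.
\begin{enumerate}
\item[(i)] If $L$ is compact and $\beta,\beta'$ are smooth, then every measurable solution $P$ of \eqref{cohom} agrees almost everywhere with a smooth map.
\item[(ii)] If $L$ is simply connected and solvable, then every smooth cocycle is smoothly cohomologous to a constant one.
\item[(iii)] Theorem \ref{main} also holds for cocycles over any closed subgroup of $\tilde G$ which contains $A$ as a normal subgroup. This includes the real and the integral upper unitriangular groups acting on $SL(n,\R)/\Gamma$, $n\ge4$.
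\end{enumerate}
\end{corollary}

\begin{remark}\rm
The homomorphism $\rho$ cannot be omitted. Take a nontrivial unitary representation of a finite quotient of $\Gamma$. Its flat bundle over $M$ has a torsion class in reduced $K$-theory, so a suitable multiple $\rho$ of the representation has a trivial bundle. A unitary trivialization is a map $\Phi$ as in \eqref{normal}. By uniqueness, the resulting cocycle is not cohomologous to a constant.
\end{remark}

\section{Preliminaries}

\subsection{Lifts and frequencies}

Until the end of Section \ref{s:linear} we fix a smooth cocycle $\beta$ with values in $U(r)$, and a pair. Every statement about the pair remains true with the indices $1$ and $2$ exchanged. The letter $N$ denotes a power of $2$.

Let $\cH=L^2(M,\C^r)$ and $\pi(g)\psi(x)=\psi(g^{-1}x)$. We identify a matrix function with the operator of multiplication by it. A \emph{lift} of $g\in G$ is an operator $w\pi(g)$, where $w:M\to U(r)$ is measurable. For example, $\tilde a$ is a lift of $a$.

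For $Y\in\g$, let $D_Y$ be the self-adjoint operator with $\pi(\exp tY)=e^{itD_Y}$. Let $Q_Y(\lambda)$ be its spectral projection for the set $\{|y|>\lambda\}$. We will use the following elementary fact. If $\nu_N$ are positive measures on $\R$ of bounded mass, then, as $N\to\infty$,
\begin{equation}\label{fourier}
\sup_{|t|\le1/N}\int|e^{ity}-1|^2d\nu_N\to0
\iff \nu_N\{|y|>\kappa N\}\to0\ \text{ for all }\kappa>0.
\end{equation}
For the forward implication one averages over $|t|\le 1/N$. The converse follows from $|e^{ity}-1|\le\min(2,|ty|)$.

We also need the following case of \cite[Theorem 2.1]{KS}. When the $Y_l$ span $\g$, as they do in example (1), it is ordinary elliptic regularity.

\begin{theorem}[Katok--Spatzier]\label{subell}
Let $Y_1,\dots,Y_m$ generate the Lie algebra $\g$. If $\psi\in\cH$ and $D_{Y_l}^s\psi\in\cH$ for all $l$ and all $s\ge1$, then $\psi$ is smooth.
\end{theorem}

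\subsection{Spectral gap}

For an integer $k\ge1$, which we omit from the notation, set
$$
\sU_{j,N}=\frac1{2k+1}\sum_{|n|\le k}\tilde u_j^{\,4kNn},\qquad
\sV_{j,N}=\frac1{2k+1}\sum_{|n|\le k}\pi\big(v_j^{\,n/(kN)}\big),
$$
and $\sT_{j,N}=\sV_{j,N}\sU_{j,N}$. Both factors are self-adjoint contractions. The operator $\sT_{j,N}$ is a convex combination of lifts. Let $\mu_{j,N}$ be the underlying probability measure on $G$.

\begin{lemma}\label{gap}
There are positive numbers $\epsilon_k\to0$ such that, for all $j$ and $N$, the measure $\mu_{j,N}$ acts with norm at most $\epsilon_k$ on the spaces $L^2_0(M)$ and $L_0^2(M\times M)$ of functions of zero average. Here $G$ acts diagonally on $M\times M$.
\end{lemma}

\begin{proof}
The matrices $u^{4kN}$ and $v^{1/(kN)}$ are simultaneously conjugate to $u^2$ and $v^2$. Hence their images $x,y$ in $G$ freely generate a discrete group $F$. Let $\sU$ and $\sV$ be the averages of $x^n$ and of $y^n$, $|n|\le k$, acting on $\ell^2(F)$. Let $S\subset F$ be the set of reduced words beginning with $y^{\pm1}$. The sets $x^nS$ are disjoint, and so are the sets $y^n(F\setminus S)$. Therefore
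$$\|\sV\sU\|\le\|1_S\sU\|+\|\sV1_{F\setminus S}\|\le2(2k+1)^{-1/2}.$$

The space $M$ has a strong spectral gap: for some $p<\infty$, a dense set of vectors in $L_0^2(M)$ has matrix coefficients in $L^p(G)$. See the introduction and Theorem 2 of \cite{KeS}. So some tensor power $L^2_0(M)^{\otimes q}$ embeds in a multiple of $L^2(G)$. Let $\tau$ be either of the two representations in the lemma. It is a sum of representations having $L_0^2(M)$ as a tensor factor. By Fell's absorption principle, the restriction of $(\tau\otimes\bar\tau)^{\otimes q}$ to $F$ embeds in a multiple of $\ell^2(F)$. As in \cite{N}, Jensen's inequality now gives, for unit vectors $f,f'$,
$$
|\langle\tau(\mu_{j,N})f,f'\rangle|^{2q}\le\int|\langle\tau(g)f,f'\rangle|^{2q}\,d\mu_{j,N}(g)\le2(2k+1)^{-1/2}.
$$
This proves the lemma.
\end{proof}

\subsection{Twisted averages}

A spectral gap survives an arbitrary unitary twist, up to a space of bounded dimension. The proof is the local-to-global argument of \cite{BRS}; compare \cite[Section 4]{AHRS} for signed graphs.

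\begin{lemma}\label{rank}
Let $G$ act on a probability space $X$ preserving the measure. Let $\mu$ be a finitely supported probability measure on $G$ whose norm on $L_0^2(X)$ is at most $\epsilon>0$. For any measurable maps $w_g:X\to U(r)$, the operator $T=\sum_g\mu(g)w_g\pi(g)$ on $L^2(X,\C^r)$ is within $r^2\sqrt{2\epsilon}$ of an operator of rank at most $\epsilon^{-2}$.
\end{lemma}

\begin{proof}
Let $n=\lceil\epsilon^{-2}\rceil$. If the claim fails, the spectral subspace of $|T|$ for $(r^2\sqrt{2\epsilon},\infty)$ has dimension at least $n$. The polar decomposition then gives orthonormal families $(\psi_l)_{l\le n}$ and $(\psi'_l)_{l\le n}$ with $\langle T\psi_l,\psi'_l\rangle>r^2\sqrt{2\epsilon}$.

Average over $l$ and expand in the coordinates of $\C^r$. The entries of $w_g$ have modulus at most $1$. So there are coordinates $\alpha,\alpha'\le r$ for which the $\C^n$-valued functions $f=n^{-1/2}(\psi_{l,\alpha})_l$ and $f'=n^{-1/2}(\psi'_{l,\alpha'})_l$ satisfy
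$$
J:=\sum_g\mu(g)\int|\langle f(g^{-1}x),f'(x)\rangle|\,dx>\sqrt{2\epsilon}.
$$
Orthonormality gives $\|f\|,\|f'\|\le1$ and $\int|\langle f(x),c\rangle|^2dx\le|c|^2/n$ for $c\in\C^n$.

Consider the matrix functions $F=ff^*/|f|$ and $F'=f'f'^*/|f'|$, with $0/0=0$. They have $L^2$ norm at most $1$, and
$$\langle F(x),F'(y)\rangle_{\HS}=\frac{|\langle f(x),f'(y)\rangle|^2}{|f(x)||f'(y)|}\le|\langle f(x),f'(y)\rangle|.$$
By the Cauchy--Schwarz inequality and the hypothesis on $\mu$,
$$
J^2\le\langle\pi(\mu)F,F'\rangle\le\epsilon+\iint|\langle f(x),f'(y)\rangle|\,dx\,dy\le\epsilon+n^{-1/2}\le2\epsilon.
$$
This is a contradiction.
\end{proof}

A lift of $g$ acts by conjugation on the space of Hilbert--Schmidt operators $\HS(\cH)=L^2(M\times M,\C^{r^2})$. This action is again a translation by $g$ followed by a unitary multiplier. Let $\widehat\sT_{j,N}$ be the convex combination of conjugations corresponding to $\sT_{j,N}$, and put $\eta_k=r^4\sqrt{2\epsilon_k}$, so that $\eta_k\to0$. Lemmas \ref{gap} and \ref{rank} show that
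\begin{equation}\label{finrank}
\sT_{j,N}\text{ and }\widehat\sT_{j,N}\text{ are within }\eta_k\text{ of operators of rank at most }\epsilon_k^{-2}.
\end{equation}

\section{Twisted averages at high frequency}\label{s:high}

The exceptional space in \eqref{finrank} depends on $N$, and so far nothing prevents it from containing rapidly oscillating functions. In this section we exclude this.

\begin{proposition}\label{key}
For every $k\ge1$, $j\in\{1,2\}$, $Y\in\g_1\cup\g_2$ and $\kappa>0$,
$$\limsup_{N\to\infty}\|\sT_{j,N}\,Q_Y(\kappa N)\|\le\eta_k.$$
\end{proposition}

\subsection{Sublinear growth of transverse derivatives}

For $a\in A$ and $Y\in\g$, the operator
$$B(a,Y)=\tilde a\,D_{\Ad(a)^{-1}Y}\,\tilde a^{-1}-D_Y$$
is multiplication by a smooth Hermitian matrix function. It is linear in $Y$, and
\begin{equation}\label{Bcoc}
B(aa',Y)=B(a,Y)+\tilde a\,B(a',\Ad(a)^{-1}Y)\,\tilde a^{-1}.
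\end{equation}
Its linear growth rate is the analogue of the degree of a cocycle over a rotation \cite{F,Kr}. Here the degree always vanishes.

\begin{lemma}\label{sublinear}
For $Y\in\g_2$ we have $\|B(u_1^n,Y)\|=o(|n|)$ in the operator norm. Consequently,
\begin{equation}\label{commute}
\sup\big\{\|[\tilde u_1^n,\pi(\exp Y)]\|:\ |n|\le N,\ Y\in\g_2,\ |Y|\le1/N\big\}\to0 .
\end{equation}
\end{lemma}

\begin{proof}
For $Y$ in the fixed space $\mathfrak z$ of $\Ad(u_1)$, write $B_n(Y)=B(u_1^n,Y)$. Then
\begin{equation}\label{conjug}
\tilde u_1^ne^{itD_Y}\tilde u_1^{-n}=e^{it(D_Y+B_n(Y))}.
\end{equation}
So the commutator in \eqref{commute} has norm at most $\|B_n(Y)\|$, and the second assertion follows from the first. Since $\|B_{-n}\|=\|B_n\|$, we take $n>0$. By \eqref{Bcoc}, $B_n=\sum_{0\le l<n}\tilde u_1^lB_1\tilde u_1^{-l}$.

\emph{Step 1: invariance.} The limit $\ell(Y)=\lim\|B_n(Y)\|/n$ is a seminorm on $\mathfrak z$. Applying \eqref{Bcoc} to $au_1^n=u_1^na$ gives
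$$\|\tilde aB_n(\Ad(a)^{-1}Y)\tilde a^{-1}-B_n(Y)\|\le2\|B(a,Y)\|.$$
So $\Ad(a)$ induces an isometry of $\mathfrak z/\ker\ell$. This isometry is unipotent, hence trivial. It follows that
\begin{equation}\label{almostinv}
\|\tilde aB_n(Y)\tilde a^{-1}-B_n(Y)\|=o(n)\qquad(a\in A).
\end{equation}
It also follows that $\ell$ vanishes on $(\Ad(u_2)-1)\g_2$, which is a complement of $\R V_2$ in $\g_2$. It remains to treat $B_n=B_n(V_2)$.

By the mean ergodic theorem, $B_n/n$ converges in $L^2$ to a bounded Hermitian matrix function $\Theta_1$. By \eqref{almostinv}, $\Theta_1$ commutes with every $\tilde a$. Define $\Theta_2$ in the same way from $u_2$ and $V_1$.

\emph{Step 2: $\Theta_1=\Theta_2=0$.} Consider sequences of operators $w_n\pi(g_n)$ with uniformly bounded matrix functions $w_n$. Write $w_n\pi(g_n)\approx w_n'\pi(g_n)$ if $w_n-w'_n\to0$ in $L^2$. This relation respects products.

By \eqref{conjug}, $\tilde u_1^n\pi(v_2^t)\tilde u_1^{-n}=w_t\pi(v_2^t)$, where $w_0=1$ and $\partial_tw_t=iw_t\,(B_n\circ v_2^{-t})$. Differentiating $w_te^{-itn\Theta_1}$ gives
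\begin{equation}\label{duhamel}
\|w_t-e^{itn\Theta_1}\|_{L^2}\le|tn|\sup_{|s|\le|t|}\|n^{-1}B_n\circ v_2^{s}-\Theta_1\|_{L^2}.
\end{equation}
The right side tends to $0$ if $n\to\infty$ and $tn$ stays bounded.

Fix positive integers $m_1,m_2$ and put $q=m_1/m_2$. Consider the sequences
$$x_j=\tilde u_j^{\,m_jn},\qquad y_j=\pi\big(v_j^{-1/(m_jn)}\big).$$
Then $x_1x_2=x_2x_1$ and $y_1y_2=y_2y_1$. By \eqref{duhamel},
$$x_1y_2\approx e^{-iq\Theta_1}y_2x_1,\qquad x_2y_1\approx e^{-i\Theta_2/q}y_1x_2 .$$
Each $\Theta_j$ commutes with $x_1$ and $x_2$. It commutes up to $\approx$ with $y_1$ and $y_2$, by continuity of translations in $L^2$. Hence $\Theta_2$ commutes with $e^{-iq\Theta_1}$ for all $q$, and so with $\Theta_1$.

The matrix $u^tv^{-1/t}$ has trace $1$, so its sixth power is the identity. Thus $W_j=(x_jy_j)^6$ is multiplication by a unitary matrix function. The relations above give
$$W_1W_2\approx e^{36i(\Theta_2/q-q\Theta_1)}W_2W_1,\qquad W_j\Theta_{j'}\approx\Theta_{j'}W_j .$$
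Pass to a subsequence along which these relations hold pointwise almost everywhere in the limit, and use compactness of $U(r)$. For almost every $x$ and every rational $q>0$, we obtain two unitary matrices which commute with $\Theta_1(x)$ and $\Theta_2(x)$ and have commutator $e^{36i(\Theta_2(x)/q-q\Theta_1(x))}$.

Take determinants on a joint eigenspace of $\Theta_1(x)$ and $\Theta_2(x)$, of dimension $d$ and with eigenvalues $\theta_1,\theta_2$. We get $36d(\theta_2/q-q\theta_1)\in2\pi\Z$ for all rational $q>0$. By continuity this expression is constant in $q$, so $\theta_1=\theta_2=0$.

\emph{Step 3: uniformity.} Let $\phi_n(x)$ be the norm of the matrix $B_n(x)$. Then $\phi_{n+n'}\le\phi_n+\phi_{n'}\circ u_1^{-n}$, and $\int\phi_n=o(n)$ by Step 2. Fix $n_0$. By unique ergodicity there is a finite set $S\subset A$ such that the average $\mathsf S$ of the translations by $S$ satisfies $\mathsf S\phi_{n_0}\le\int\phi_{n_0}+1$ everywhere. Since $A$ is abelian, $\mathsf S\phi_{ln_0}\le l(\int\phi_{n_0}+1)$ for all $l\ge1$. By \eqref{almostinv}, $\sup|\mathsf S\phi_n-\phi_n|=o(n)$. Hence $\ell(V_2)\le(\int\phi_{n_0}+1)/n_0$. Let $n_0\to\infty$.
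\end{proof}

\subsection{Two commuting groups in the limit}

Normalize the norm on $\g_j$ by $|V_j|=1$, and put
$$\mathcal G_j(N)=\{\tilde u_j^n:|n|\le N\}\cup\{\pi(\exp Y):Y\in\g_j,\ |Y|\le1/N\}.$$

\begin{lemma}\label{proj}
There are orthogonal projections $p_N$ on $\cH$, of rank at most $r$, such that, as $N\to\infty$,
\begin{enumerate}
\item[(i)] $\sup\{\|[g,p_N]\|_{\HS}:g\in\mathcal G_1(N)\cup\mathcal G_2(N)\}\to0$;
\item[(ii)] $\|p_{2N}-p_N\|_{\HS}\to0$;
\item[(iii)] $\limsup\|\sT_{j,N}(1-p_N)\|\le\eta_k$ for all $k$ and $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\omega$ be a non-principal ultrafilter on the set of powers of $2$. Let $\cH_\omega$ be the Hilbert space of bounded sequences in $\cH$, with norm $\lim_\omega\|\psi_N\|$, modulo null sequences. A bounded sequence of operators acts on $\cH_\omega$, and its norm is the $\omega$-limit of the norms. For sequences of bounded rank the same is true of Hilbert--Schmidt norms.

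Let $\bG_j$ be the group of unitary operators on $\cH_\omega$ generated by all sequences $(g_N)$ with $g_N\in\mathcal G_j(N)$. By \eqref{commute} and its symmetric version, \emph{$\bG_1$ and $\bG_2$ commute}. The operator $\sT_j=(\sT_{j,N})$ is a convex combination of elements of $\bG_j$, each a product of at most $4k^2+1$ generators.

\emph{Step 1: a finite dimensional $\bG_j$-invariant subspace has dimension $d\le r$.} Represent an orthonormal basis of the subspace by orthonormal $d$-tuples in $\cH$. View each tuple as the columns of an $r\times d$ matrix function $\Psi_N$. Put $F_N=(\Psi_N^*\Psi_N)^{1/2}$, so that $\int F_N^2=I_d$.

Let $(g_N)\in\bG_j$, where $g_N$ is a lift of $h_N$. There is $c\in U(d)$ with $g_N\Psi_N-\Psi_Nc\to0$; all limits in this step are taken in $L^2$ along $\omega$. The Powers--St{\o}rmer inequality $\|X^{1/2}-X'^{1/2}\|_{\HS}^2\le\tr|X-X'|$ for positive matrices gives
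$$\pi(h_N)F_N-c^*F_Nc\to0.$$
The same holds for $F_N^0=F_N-\int F_N$. So the function $K_N(x,y)=\tr(F_N^0(x)F_N^0(y))$, which has zero average, is asymptotically invariant under $h_N$. Lemma \ref{gap}, for some $k$ with $\epsilon_k<1$, implies $K_N\to0$.

Now $K_N$ is the kernel of a positive operator of rank at most $d^2$ and of trace $\|F_N^0\|^2$. Hence $F_N^0\to0$, and therefore $F_N\to I_d$. Since $F_N(x)$ has rank at most $r$, we get $d\le r$.

It follows that $\bG_j$ has a largest finite dimensional invariant subspace. This subspace is preserved by every unitary operator commuting with $\bG_j$, in particular by the other group. So it is the same for $j=1$ and $j=2$. Call it $\cW$, and let $p$ be the orthogonal projection onto it.

\emph{Step 2: $\|\sT_j(1-p)\|\le\eta_k$.} By \eqref{finrank}, $\sT_1$ is within $\eta_k$ of an operator of finite rank. So for $\eta>\eta_k$ the spectral subspace of $|\sT_1|$ for $[\eta,\infty)$ is finite dimensional. It is $\bG_2$-invariant, so it lies in $\cW$. The case $j=2$ is symmetric.

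\emph{Step 3: almost invariant projections are almost contained in $\cW$.} Put $\Delta_N(q)=\sup_{g\in\mathcal G_1(N)}\|[g,q]\|_{\HS}$. We claim that there is $C_0$, independent of $\omega$, such that every sequence $q=(q_N)$ of orthogonal projections of rank at most $r$ satisfies
\begin{equation}\label{stab}
\|(1-p)q\|_{\HS}\le C_0\lim\nolimits_\omega\Delta_N(q_N).
\end{equation}
Fix $k$ with $\eta_k<1/2$. Let $\widehat\sT$ be the convex combination of conjugations on $\HS(\cH_\omega)$ corresponding to $\sT_1$. The space $\HS(\cH_\omega)=\cH_\omega\otimes\overline{\cH_\omega}$ embeds isometrically and equivariantly in $\HS(\cH)_\omega$. By \eqref{finrank}, the spectral subspace $\mathcal Z$ of $|\widehat\sT|$ for $[1/2,\infty)$ is therefore finite dimensional. It is invariant under conjugation by $\bG_2$.

If $(Z_l)$ is an orthonormal basis of $\mathcal Z$, then $\sum Z_lZ_l^*$ is a positive compact operator commuting with $\bG_2$. Its eigenspaces for nonzero eigenvalues lie in $\cW$, so $Z_l=pZ_l$. Thus $Z=(1-p)q$ is orthogonal to $\mathcal Z$. Since $p$ commutes with $\bG_1$,
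$$\tfrac12\|Z\|_{\HS}\le\|Z-\widehat\sT Z\|_{\HS}\le\|q-\widehat\sT q\|_{\HS}\le(4k^2+1)\lim\nolimits_\omega\Delta_N(q_N).$$
This proves \eqref{stab}.

\emph{Step 4: choice of $p_N$.} Let $d_N\in\{0,\dots,r\}$ be the largest $d$ for which some orthogonal projection of rank $d$ has $\Delta_N\le1/(2C_0)$. Let $p_N$ minimize $\Delta_N$, to within $1/N$, among orthogonal projections of rank $d_N$. This choice does not involve $\omega$.

By \eqref{stab}, $p$ is injective on the range of $(p_N)$, so $\lim_\omega d_N\le\dim\cW$. On the other hand, $p$ is represented by projections $q_N$ of rank $\dim\cW$, and $\lim_\omega\Delta_N(q_N)=0$ because $p$ commutes with $\bG_1$. Hence $\lim_\omega d_N=\dim\cW$ and $\lim_\omega\Delta_N(p_N)=0$. Using \eqref{stab} again, we conclude that $(p_N)=p$.

This gives (i) and (iii) along $\omega$. Every element of $\mathcal G_j(2N)$ is a product of two elements of $\mathcal G_j(N)$, and conversely. So replacing $N$ by $2N$ in the whole construction changes neither $\bG_j$ nor $\cW$. Thus $(p_{2N})=p$ as well, which gives (ii) along $\omega$. Since $\omega$ is arbitrary, the lemma follows.
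\end{proof}

\subsection{Proof of Proposition \ref{key}}

Write $Q=Q_Y$. By Lemma \ref{proj}(iii), it suffices to show that $\|Q(\kappa N)p_N\|_{\HS}\to0$ for all $\kappa>0$. Let $\lambda_N$ be the least $\lambda\ge0$ with $\|Q(\lambda)p_N\|^2_{\HS}\le1/2$. We first prove that
\begin{equation}\label{quant}
\|Q(\lambda_N+\kappa N)p_N\|_{\HS}\to0\qquad\text{for all }\kappa>0 .
\end{equation}

Let $\nu_N(dx,dy)$ be the joint spectral measure of the vector $p_N\in\HS(\cH)$ for left and right multiplication by $D_Y$. Then $\|[e^{itD_Y},p_N]\|_{\HS}^2=\int|e^{it(x-y)}-1|^2d\nu_N$. By Lemma \ref{proj}(i) and \eqref{fourier}, $\nu_N\{|x-y|\ge\kappa'N\}\to0$ for every $\kappa'>0$.

Divide $(\lambda_N,\lambda_N+\kappa N]$ into $n$ equal intervals. One of them, $I$, has $\nu_N\{|x|\in I\}\le1/n$. Let $\lambda$ be its midpoint and put $q=Q(\lambda)$. Then $\|[q,p_N]\|_{\HS}^2$ is the $\nu_N$-measure of the set where exactly one of $|x|,|y|$ exceeds $\lambda$. Hence
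$$\|[q,p_N]\|_{\HS}^2\le\nu_N\{|x|\in I\}+\nu_N\{|x-y|\ge\kappa N/(2n)\}\le1/n+o(1).$$
The positive operator $X=p_Nqp_N$ has trace at most $1/2$, so
$$\|[q,p_N]\|_{\HS}^2=2\tr(X-X^2)\ge\tr X=\|qp_N\|_{\HS}^2 .$$
Since $n$ is arbitrary, \eqref{quant} follows.

By \eqref{quant} and Lemma \ref{proj}(ii), for each $\kappa>0$ we have $\lambda_{2N}\le\lambda_N+\kappa N$ for all large $N$. Summing over the scales gives $\lambda_N=o(N)$. Together with \eqref{quant}, this proves the proposition. \qed

\section{Proof of Theorem \ref{linear}}\label{s:linear}

\subsection{An a priori estimate}

\begin{lemma}\label{apriori}
Let $Y\in\g_2$, let $\epsilon>0$, and let $s\ge1$ be an integer. There are $C$ and $N_0$ with the following property. Suppose that $\psi,e\in\cH$, that $f$ is smooth, and that $(\tilde u_1-1)\psi=f+e$. Let $\sigma(dx,dy)$ be the joint spectral measure of $\psi$ for the commuting operators $D_{V_1},D_Y$. Then for $N\ge N_0$,
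\begin{multline*}
\sigma\{|x|\le N,\ N/2<|y|\le N\}\le\epsilon\,\sigma\{N/8<|y|\le4N\}\\
+CN^2\|e\|^2+CN^{-2s}\big(\|\psi\|^2+\|f\|_{C^{s+1}}^2\big).
\end{multline*}
\end{lemma}

\begin{proof}
Take a smooth function $0\le\chi\le1$, equal to $1$ for $1/2\le|y|\le1$ and supported in $1/4\le|y|\le2$. Put $\varphi=\chi(D_Y/N)\psi$ and $m=\sigma\{N/8<|y|\le4N\}^{1/2}$. The operator $\sV_{1,N}$ is a function of $D_{V_1}$, and this function is at least $\cos1>1/2$ on $[-N,N]$. So the square root of the left side in the lemma is at most
\begin{equation}\label{ap1}
2\|\sV_{1,N}\varphi\|\le2\|\sT_{1,N}\varphi\|+2\|(\sU_{1,N}-1)\varphi\|.
\end{equation}
Since $\varphi=Q_Y(N/8)\varphi$, Proposition \ref{key} gives $\|\sT_{1,N}\varphi\|\le2\eta_km$ for large $N$.

Given $\delta>0$, use Lemma \ref{sublinear} to choose a power of two $n_0$ with $\|B(u_1^{n_0},Y)\|\le\delta n_0$. Put $W=\tilde u_1^{n_0}$. For $N\ge n_0$,
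\begin{equation}\label{ap2}
\|(\sU_{1,N}-1)\varphi\|\le(4k^2N/n_0)\,\|(W-1)\varphi\|.
\end{equation}
Since $u_1$ commutes with $\exp tY$, the function $W(t)=e^{itD_Y}We^{-itD_Y}$ is smooth in the operator norm, with bounded derivatives. Moreover, $\|W'(0)\|\le\delta n_0$. Write $\chi(y)=\int\hat\chi(t)e^{ity}dt$. Taylor's formula gives, in the operator norm,
\begin{align*}
\chi(D_Y/N)W&=\int\hat\chi(t)\,W(t/N)\,e^{itD_Y/N}dt\\
&=\sum_{l=0}^s\frac{(-i)^l}{l!\,N^l}W^{(l)}(0)\,\chi^{(l)}(D_Y/N)+O(N^{-s-1}).
\end{align*}
We also have
$$(W-1)\varphi=[W,\chi(D_Y/N)]\psi+\chi(D_Y/N)\sum_{0\le n<n_0}\tilde u_1^n(f+e).$$
Since $\|\chi^{(l)}(D_Y/N)\psi\|\le m\sup|\chi^{(l)}|$, it follows that
\begin{multline*}
\|(W-1)\varphi\|\le\Big(\frac{\delta n_0\sup|\chi'|}N+\frac C{N^2}\Big)m+n_0\|e\|\\
+CN^{-s-1}\big(\|\psi\|+\|f\|_{C^{s+1}}\big).
\end{multline*}
Insert this in \eqref{ap2} and \eqref{ap1}. The resulting coefficient of $m$ is $4\eta_k+8k^2\delta\sup|\chi'|+C/N$. It is as small as we wish if we choose first $k$, then $\delta$, and then $N_0$. Squaring gives the lemma.
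\end{proof}

Suppose now that $(\tilde u_j-1)\psi=f_j+e_j$ for both $j=1,2$. Let $\sigma$ be the joint spectral measure of $\psi$ for $D_{V_1},D_{V_2}$, and write $|\xi|=\max(|x|,|y|)$. Add Lemma \ref{apriori} for $Y=V_2$ to its symmetric version, and sum over the scales from $N_1\ge N_0$ to $N_2$. Each positive number lies in five of the intervals $(N/8,4N]$. Hence
\begin{multline}\label{summed}
\sigma\{N_1/2<|\xi|\le N_2\}\le10\epsilon\,\sigma\{|\xi|>N_1/8\}+CN_2^2\max_j\|e_j\|^2\\
+CN_1^{-2s}\big(\|\psi\|^2+\max_j\|f_j\|^2_{C^{s+1}}\big).
\end{multline}

\subsection{Regularity}

We prove part (a). Let $t(N)=\sigma\{|\xi|>N\}$. Taking $e_j=0$ and $N_2\to\infty$ in \eqref{summed}, we get
$$t(N/2)\le10\epsilon\,t(N/8)+CN^{-2s}\qquad(N\ge N_0).$$
If $10\epsilon\cdot4^{2s}\le1/2$, induction shows that $N^{2s}t(N)$ is bounded. This holds for every $s$.

Now let $Y\in\g_2$ and $t_Y(N)=\|Q_Y(N)\psi\|^2$. In Lemma \ref{apriori} the region $|x|>N$ has mass at most $t(N)=O(N^{-2s})$. Summing the lemma over the scales therefore gives $t_Y(N/2)\le5\epsilon\,t_Y(N/8)+CN^{-2s}$. As before, $t_Y(N)=O(N^{-2s})$ for every $s$.

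Thus $\psi$ is in the domain of every power of $D_Y$. This holds for all $Y\in\g_1\cup\g_2$ and for every pair. By admissibility and Theorem \ref{subell}, $\psi$ is smooth. \qed

\subsection{Existence}

We prove part (b). Let $\mathcal I\subset\cH$ be the space of vectors fixed by $\tilde u_1$ and $\tilde u_2$. Pointwise inner products of its elements are constant, since $u_1$ is ergodic. So $\dim\mathcal I\le r$. The space $\mathcal I$ is $A$-invariant, and hence is spanned by joint eigenvectors of $A$. These are smooth, by part (a) applied to the product of $\beta$ with a character.

The component of $b$ along an eigenvector is a coboundary if the character is nontrivial, and a homomorphism if it is trivial. So we may assume that $b$ takes values in $\mathcal I^\perp$.

It is then enough to show that
$$R=R(N)=\max\{\|b(u_j^n)\|:0\le n\le N,\ j=1,2\}$$
is bounded. Indeed, a bounded cocycle in a Hilbert space is a coboundary. So there is $\psi\in\mathcal I^\perp$ with $b(u_j)=(\tilde u_j-1)\psi$ for $j=1,2$. For $a\in A$, the vector $b(a)-(\tilde a-1)\psi$ lies in $\mathcal I$ by commutativity. It also lies in $\mathcal I^\perp$, so it vanishes. By part (a), $\psi$ is smooth.

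Suppose instead that $R(N)\to\infty$.

\emph{Step 1: approximate solutions.} Let $I_1,I_2\subset[0,2N)$ be intervals of $N$ consecutive integers. Let $E_j$ and $\psi_j$ be the averages of $\tilde u_j^n$ and of $b(u_j^n)$ over $n\in I_j$. The average of $b(u_1^{n_1}u_2^{n_2})$ over $I_1\times I_2$ is
\begin{equation}\label{twoways}
\psi=\psi_1+E_1\psi_2=\psi_2+E_2\psi_1 ,
\end{equation}
and $\|\psi_j\|\le2R$. Shifting $I_j$ by $n$ replaces $\psi$ with $b(u_j^n)+\tilde u_j^n\psi$. So the intervals can be chosen to make $\|\psi\|\ge R/2$.

We have $(\tilde u_j-1)\psi=(E_1E_2-1)b(u_j)$ and $\|E_jb(u_j)\|=\|b(u_j^N)\|/N$. Therefore $w_N=\psi/R\in\mathcal I^\perp$ satisfies
\begin{equation}\label{wN}
\tfrac12\le\|w_N\|\le4,\qquad(\tilde u_j-1)w_N=-b(u_j)/R+e_j,\qquad\|e_j\|\le1/N .
\end{equation}

\emph{Step 2: $w_N$ has frequency $o(N)$.} For a bounded sequence $\varphi=(\varphi_N)$ in $\cH$, define the seminorms
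$$[\varphi]_j=\limsup_{N\to\infty}\ \sup_{|t|\le1/N}\|\pi(v_j^t)\varphi_N-\varphi_N\| .$$
We show that $[w]_1=[w]_2=0$. Given $\delta>0$, choose $n_0$ with $\|B(u_1^{n_0},V_2)\|\le\delta n_0$. The identity $b(u_1^{n+n_0})=b(u_1^{n_0})+\tilde u_1^{n_0}b(u_1^n)$ gives
$$\|D_{V_2}b(u_1^{n+n_0})\|\le\|D_{V_2}b(u_1^n)\|+C_\delta+2\delta n_0R\qquad(0\le n\le2N).$$
So $\|D_{V_2}\psi_1\|\le C'_\delta N+4\delta NR$. Since $R\to\infty$ and $\delta$ is arbitrary, $[\psi_1/R]_2=0$. By symmetry, $\varphi=\psi_2/R$ satisfies $[\varphi]_1=0$.

Fix $k$ and a power of two $K$, and put
$$\varphi'=\sT_{1,N/K}^*\varphi=\sU_{1,N/K}\sV_{1,N/K}\varphi.$$
Since $[\varphi]_1=0$, we have $\sV_{1,N/K}\varphi-\varphi\to0$. Also $\|E_1\sU_{1,N/K}-E_1\|\le8k^2/K$. Hence
$$\limsup\|E_1\varphi'-E_1\varphi\|\le16k^2/K.$$
Taking adjoints in Proposition \ref{key} gives $\limsup\|Q_{V_2}(\kappa N)\varphi'\|\le2\eta_k$ for every $\kappa>0$. So $[\varphi']_2\le4\eta_k$, and then $[E_1\varphi']_2\le4\eta_k$ by \eqref{commute}. Therefore
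$$[E_1\varphi]_2\le4\eta_k+32k^2/K.$$
Letting $K\to\infty$ and then $k\to\infty$, we get $[E_1\varphi]_2=0$. By \eqref{twoways}, $[w]_2=0$. The proof that $[w]_1=0$ is symmetric.

\emph{Step 3: $w_N$ has bounded frequency.} Let $\sigma_N$ be the joint spectral measure of $w_N$ for $D_{V_1},D_{V_2}$. By Step 2 and \eqref{fourier}, $\sigma_N\{|\xi|>\kappa N\}\to0$ for every $\kappa>0$. Apply \eqref{summed} to \eqref{wN}, with $s=1$ and $N_2=\kappa N$, where $\kappa$ is a negative power of two. We obtain
$$\limsup_N\sigma_N\{|\xi|>N_1/2\}\le160\epsilon+C_\epsilon\kappa^2+C_\epsilon N_1^{-2}.$$
Let $\kappa\to0$, then $N_1\to\infty$, and then $\epsilon\to0$. This gives
\begin{equation}\label{tight}
\lim_{\lambda\to\infty}\limsup_N\|Q_{V_1}(\lambda)w_N\|=0.
\end{equation}

\emph{Step 4: contradiction.} By \eqref{wN}, every weak limit point of $w_N$ lies in $\mathcal I\cap\mathcal I^\perp$. So $w_N\to0$ weakly. Fix $k$ with $\eta_k<1/16$. By \eqref{tight}, there is a fixed scale $N'$ with $\limsup_N\|\sV_{1,N'}w_N-w_N\|<1/4$. By \eqref{wN}, $\sU_{1,N'}w_N-w_N\to0$. By \eqref{finrank} and weak convergence, $\limsup_N\|\sT_{1,N'}w_N\|\le4\eta_k<1/4$. Together these give $\limsup\|w_N\|<1/2$, contrary to \eqref{wN}. \qed

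\section{Invariant connections, proof of Theorem \ref{main} and a conjecture}\label{s:main}

The existence of an invariant connection on $M\times L$ is a linear problem, with coefficients twisted by $\Ad\beta$ and by the unipotent action of $A$ on $\g$. We first extend Theorem \ref{linear} to coefficients of this kind. As in \cite{DK,DT}, this is done by induction along a filtration.

\subsection{Modules with a filtration}

For a real linear representation $\cE$ of $A$, let $\cE^u$ be the sum of its finite dimensional submodules on which $A$ acts unipotently. Call $\cE$ \emph{rigid} if $\cE^u$ is finite dimensional and
$$H^0(A,\cE/\cE^u)=H^1(A,\cE/\cE^u)=0,$$
where $A$ is regarded as a discrete group.

\begin{lemma}\label{ext}
Let $0\to\cE_1\to\cE\to\cE_2\to0$ be exact, with $\cE_1$ and $\cE_2$ rigid. Then $\cE$ is rigid, and $0\to\cE_1^u\to\cE^u\to\cE_2^u\to0$ is exact.
\end{lemma}

\begin{proof}
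Put $\mathcal R=\cE_1/\cE_1^u$. The module $\Hom(\cE_2^u,\mathcal R)$ is an iterated extension of copies of $\mathcal R$, so its first cohomology vanishes. Hence $\cE_2^u$ lifts to a submodule of $\cE/\cE_1^u$. Let $\mathcal F\subset\cE$ be the preimage of this submodule. It is an extension of $\cE_2^u$ by $\cE_1^u$, so it is finite dimensional and unipotent. The quotient $\cE/\mathcal F$ is an extension of $\cE_2/\cE_2^u$ by $\mathcal R$, so its $H^0$ and $H^1$ vanish. In particular $\mathcal F=\cE^u$.
\end{proof}

\begin{lemma}\label{conformal}
Let $\beta=e^\lambda\beta_0$, where $\lambda$ is a smooth real cocycle and $\beta_0$ is a smooth $O(r)$-valued cocycle. Then $\cE=C^\infty(M,\R^r)$, with the action \eqref{twist}, is rigid. Moreover, there is a smooth function $\phi$ such that $e^{-2\phi(x)}\langle\psi(x),\psi'(x)\rangle$ is constant for all $\psi,\psi'\in\cE^u$.
\end{lemma}

\begin{proof}
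By Theorem \ref{linear} for the trivial cocycle, $\lambda(a,x)=\lambda_0(a)+\phi(ax)-\phi(x)$, where $\lambda_0$ is a homomorphism and $\phi$ is smooth. After multiplying all functions by $e^{-\phi}$, we may assume that $\lambda=\lambda_0$.

If $\lambda_0=0$, the action preserves the $L^2$ norm. So $\cE^u$ is the space of invariant vectors, and their pointwise inner products are constant by ergodicity. The quotient $\cE/\cE^u$ is isomorphic to the orthogonal complement of $\cE^u$ in $\cE$. This complement has no invariant vectors, and its $H^1$ vanishes by Theorem \ref{linear}(b).

If $\lambda_0\ne0$, choose $a$ with $\lambda_0(a)<0$. Since $\Ad(a)$ is unipotent and $\beta_0$ is orthogonal, the $C^s$ norms of the map $a^n$ and of $\beta_0(a^n,\cdot)$ grow polynomially in $n$. So the series $\sum_{n\ge0}\tilde a^n$ converges on $\cE$ and inverts $1-\tilde a$. Then $\cE^u=0$. Since $A$ is abelian, every cocycle $b$ is the coboundary of $(\tilde a-1)^{-1}b(a)$.
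\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $A$ act on the principal bundle $M\times L$ by $\hat a(x,l)=(ax,\beta(a,x)l)$. Identify $\g$ with the Lie algebra of vector fields on $M$ that generate the action of $G$. Let $\mathfrak X$ be the Lie algebra of smooth vector fields on $M\times L$ which are invariant under right translations by $L$ and project to elements of $\g$. There is an exact sequence of Lie algebras and $A$-modules
$$0\to C^\infty(M,\mathfrak l)\to\mathfrak X\to\g\to0 .$$
Here $\mathfrak l$ is the Lie algebra of $L$, and $A$ acts on the first term by \eqref{twist} for the cocycle $\Ad\beta$.

\emph{Step 1: a lift of $\g$.} Every irreducible finite dimensional real representation of $L$ preserves an inner product up to scalar factors. For compact $L$ this is clear. A connected amenable $L$ is compact modulo its radical, and by Lie's theorem the radical acts by real or complex scalars. So $\mathfrak l$ has an $\Ad(L)$-invariant filtration $(\mathfrak l_n)$ such that $L$ acts conformally on each $\mathfrak l_n/\mathfrak l_{n-1}$.

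By Lemmas \ref{ext} and \ref{conformal}, $C^\infty(M,\mathfrak l)$ is rigid. The finite dimensional unipotent module $\g$ is rigid too. With $\mathfrak f=C^\infty(M,\mathfrak l)^u$, Lemma \ref{ext} gives an exact sequence of finite dimensional spaces
$$0\to\mathfrak f\to\mathfrak X^u\to\g\to0 .$$
The bracket is $A$-equivariant, and tensor products of unipotent modules are unipotent. So $\mathfrak X^u$ is a Lie subalgebra. By Levi's theorem it contains a subalgebra $\mathfrak s$ which projects isomorphically onto $\g$.

\emph{Step 2: the lift is unique.} The spaces $\mathfrak f_n=\mathfrak f\cap C^\infty(M,\mathfrak l_n)$ are ideals of $\mathfrak X^u$, and $\mathfrak f_n/\mathfrak f_{n-1}$ embeds in $C^\infty(M,\mathfrak l_n/\mathfrak l_{n-1})^u$. By Lemma \ref{conformal}, this quotient carries an inner product
$$(\psi,\psi')=e^{-2\phi(x)}\langle\psi(x),\psi'(x)\rangle$$
which does not depend on $x$. An element $Z\in\mathfrak s$ lying over $Y\in\g$ acts on the quotient as differentiation along $Y$ plus a pointwise infinitesimally conformal map. Differentiating the constant $(\psi,\psi')$ along $Y$ at one point, we get
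$$(Z\psi,\psi')+(\psi,Z\psi')=c_Z(\psi,\psi')$$
with $c_Z$ independent of $\psi$ and $\psi'$.

Thus $\mathfrak s$ acts on $\mathfrak f_n/\mathfrak f_{n-1}$ through a Lie algebra of the form $\R\oplus so(d)$. Since $\mathfrak s$ is semisimple without compact factors, this action is trivial. By complete reducibility, $[\mathfrak s,\mathfrak f]=0$. Hence $\mathfrak s$ is the derived algebra of the centralizer of $\mathfrak f$ in $\mathfrak X^u$. In particular, $\mathfrak s$ is unique, and therefore $A$-invariant.

The fields in $\mathfrak s$ span an $A$-invariant flat principal connection on $M\times L$. It is the only one. Indeed, for any such connection the horizontal lifts of $\g$ form a subalgebra and a submodule isomorphic to $\g$. This subalgebra lies in $\mathfrak X^u$, so it equals $\mathfrak s$.

\emph{Step 3: the normal form.} Pull the connection back to the simply connected manifold $\tilde G$, and let $g\mapsto(g,\Phi(g))$ be a parallel section. Every parallel section has the form $\Phi l$ with $l\in L$ constant.

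The pulled back connection is preserved by two commuting actions: that of $\tilde\Gamma$ by $(g,l)\mapsto(g\gamma,l)$, and that of $A$ by $(g,l)\mapsto(ag,\beta(a,g\tilde\Gamma)l)$. So there are constants $\rho(\gamma),z(a)\in L$ with
$$\Phi(g\gamma)=\Phi(g)\rho(\gamma),\qquad\beta(a,g\tilde\Gamma)\Phi(g)=\Phi(ag)z(a).$$
These identities show that $\rho$ and $z$ are homomorphisms. Replacing $g$ by $g\gamma$ in the second one shows that they commute. This proves \eqref{normal}.

Conversely, any $\Phi'$ satisfying \eqref{normal} for some $(z',\rho')$ is a parallel section of the pull-back of an $A$-invariant flat connection. By Step 2, $\Phi'=\Phi l$ for some $l\in L$, so $(z',\rho')$ is conjugate to $(z,\rho)$. If $\beta'$ is given by \eqref{cohom}, then $P\Phi$ serves for $\beta'$ with the same $(z,\rho)$. If two cocycles have the same $(z,\rho)$, with maps $\Phi$ and $\Phi'$, then $P=\Phi'\Phi^{-1}$ descends to $M$ and solves \eqref{cohom}. \qed

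\medskip
\noindent\emph{Proof of Corollary \ref{cor}.}
(i) Embed $L$ in $U(n)$. Then $P$ is a bounded invariant vector for the smooth unitary cocycle $X\mapsto\beta'X\beta^{-1}$ on $n\times n$ matrices. Apply Theorem \ref{linear}(a).

(ii) For any homomorphism $\rho:\tilde\Gamma\to\R$, a partition of unity gives a smooth $\Phi:\tilde G\to\R$ with $\Phi(g\gamma)=\Phi(g)+\rho(\gamma)$. The real cocycle $\Phi(ag)-\Phi(g)$ is cohomologous to a constant by Theorem \ref{linear}. By the uniqueness in Theorem \ref{main}, $\rho=0$. A simply connected solvable group $L$ has a subnormal series with quotients $\R$. So every homomorphism $\tilde\Gamma\to L$ is trivial, and the map $\Phi$ in \eqref{normal} descends to $M$.

(iii) The larger group permutes the $A$-invariant flat connections. There is only one, so it is invariant under the larger group, and Step 3 applies. \qed

\subsection{A conjecture on non-amenable targets}

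Amenability of $L$ is used only to reduce $\Ad\beta$ to isometric cocycles. The isometry property is essential in Section \ref{s:high}. Without it, there is no a priori linear bound on the transverse derivatives of $\beta(u_1^n,\cdot)$, and our proof of \eqref{commute} breaks down. We do not know how to treat $L=SL(2,\R)$, but we expect the same normal form in general.

\begin{conj}
Every smooth cocycle over an admissible action, with values in any connected Lie group, has the form \eqref{normal}.
\end{conj}

\end{document}
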